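# The $(q,t)$-hook formula for $d$-complete posets: exchange identity, proof, extension and Selberg integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $(q,t)$-deformation of the Peterson–Proctor hook formula that Okada conjectured for all $d$-complete posets, and extend it to multiply laced heaps. The proof rests on an exchange identity, obtained by interpolation from an identity for Macdonald polynomials. A limit of the same identity evaluates a Selberg integral for every extremal weight of every integrable highest weight module over a symmetrizable Kac–Moody algebra. This settles the extremal case of the Mukhin–Varchenko conjecture.

## 1. Introduction

Okada [Ok10] attached a two-parameter weight to the $P$-partitions of a $d$-complete poset, and conjectured that their generating function is a product over hooks. He proved this for shapes and shifted shapes. Ishikawa [Is13] added birds and banners, two more of Proctor's fifteen irreducible classes. Sums of the same form occur as vertex functions of zero-dimensional quiver varieties. Their factorization has been proved in type $A$ [DS22] and for minuscule weights of type $D$ [DJ25], and is conjectured in general [DKL25]. We know of no earlier proof of Okada's conjecture for all $d$-complete posets.

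Our method comes from Han's proof of the Nekrasov–Okounkov formula [Ha10]. Han translates hook lengths into root data, recognizes an identity of Macdonald at infinitely many values of a parameter, and concludes by interpolation. We apply this scheme to one colour of the poset at a time, with four outcomes.

(1) We derive an exchange identity with free parameters from the skew Cauchy identity for Macdonald polynomials.

(2) We prove Okada's conjecture, without using the classification.

(3) We extend the formula to multiply laced Dynkin diagrams.

(4) We evaluate Selberg integrals attached to arbitrary elements of arbitrary Weyl groups, including the exceptional types.

For background see [Ma95, Ch. VI; Lu93; St01]. Write $(u)_\infty=\prod_{j\ge0}(1-uq^j)$ and $(u)_n=(u)_\infty/(uq^n)_\infty$ for $n\in\mathbb Z$. Put
$$f(n;u)=f_t(n;u)=\frac{(tu)_n}{(qu)_n},\qquad \Pi(z;t)=\frac{(tz)_\infty}{(z)_\infty}.$$

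Let $b_1,\dots,b_n$ and $a_2,\dots,a_n$ be integers with $a_j\ge b_j$. Let $p_1,\dots,p_n$ be indeterminates and $u_{ij}=p_i/p_j$. For $k\in\mathbb Z^n$ define
$$R(k)=\prod_{j}f(k_j-b_j;1)f(a_j-k_j;1)\prod_{i<j}\frac{f(k_i-b_j;u_{ij})f(k_i-a_j;u_{ij}/t)f(b_i-k_j;u_{ij}/t)f(a_i-k_j;u_{ij})}{f(k_i-k_j;u_{ij})f(k_i-k_j;u_{ij}/t)},$$
where the factors containing $a_1$ are omitted. Let $R^-(k)$ be the product of those factors that do not contain $k_1$.

**Theorem 1.1** [exchange identity]. *With sums over $k_1\ge b_1$ and $b_j\le k_j\le a_j$ for $j\ge2$, we have*
$$\sum_{k_1,\dots,k_n}R(k)\,z^{k_1+\dots+k_n}=\Pi(z;t)\,z^{\sum a_j+\sum b_j}\sum_{k_2,\dots,k_n}R^-(k)\,z^{-k_2-\dots-k_n}.\tag{1.1}$$

This is a relative of the hypergeometric transformations in [LSW09; HLNR22]. What is new here is its use.

Let $(C_{ij})$ be a symmetrizable generalized Cartan matrix. Thus $(\alpha_i,\alpha_j)=d_iC_{ij}$ with positive integers $d_i$, and $s_i\alpha_j=\alpha_j-C_{ij}\alpha_i$. Let $\Lambda$ be a dominant integral weight.

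*Definition 1.1.* A word $(i_1,\dots,i_\ell)$ is *admissible* if all the numbers
$$m_k=\langle s_{i_{k-1}}\cdots s_{i_1}\Lambda,\alpha_{i_k}^\vee\rangle$$
are positive, and *minuscule* if they all equal $1$. Its *end weight* is $\mu=s_{i_\ell}\cdots s_{i_1}\Lambda$. Its *hook roots* are the positive roots $\beta_k=s_{i_\ell}\cdots s_{i_{k+1}}\alpha_{i_k}$.

Every extremal weight, that is, every element of the Weyl orbit of $\Lambda$, is an end weight.

Consider a minuscule word, with $\Lambda$ the fundamental weight at $i_1$. Its *heap* $P$ is the set $\{1,\dots,\ell\}$, with the order generated by putting $l$ below $k$ whenever $k<l$ and $C_{i_ki_l}\ne0$. The element $x$ has *colour* $i_x$, and we write $\alpha_x,d_x,z_x$ for $\alpha_{i_x},d_{i_x},z_{i_x}$.

We obtain $\hat P$ by adding a top element $\hat1$, regarded as letter number $0$. It has a new colour $o$, adjacent only to $i_1$, with $C_{i_1o}=-1$ and $(\alpha_o,\alpha_{i_1})=-d_{i_1}$. A *$P$-partition* is an order-reversing map $\sigma:\hat P\to\mathbb N$ with $\sigma(\hat1)=0$. We put $z^\sigma=\prod_{x\in P}z_x^{\sigma(x)}$ and $\sigma_{xy}=\sigma(x)-\sigma(y)$.

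The connected $d$-complete posets, coloured by their top trees, are exactly the heaps that arise from simply laced diagrams. Moreover $z^{\beta_x}=\prod_i z_i^{n_i}$, where $\beta_x=\sum n_i\alpha_i$, is the hook monomial of $x$ [Pr99; St01; NaO19, §2]. These posets are ranked, and $\rho=\rho(x,y)$ denotes the difference of ranks. Okada's weight is the following quotient of products over pairs $x<y$ in $\hat P$:
$$W(\sigma)=\frac{\prod_{\text{adjacent colours}}f(\sigma_{xy};t^{(\rho-1)/2})}{\prod_{\text{equal colours}}f(\sigma_{xy};t^{\rho/2})\,f(\sigma_{xy};t^{\rho/2-1})}.$$

**Theorem 1.2** [Okada's conjecture]. *For every connected $d$-complete poset $P$ we have*
$$\sum_\sigma W(\sigma)\,z^\sigma=\prod_{x\in P}\Pi(z^{\beta_x};t).\tag{1.2}$$

For a general diagram put $t_d=q(t/q)^d$ and $\tau_d=t_d^{1/2}$. Give each covering pair $x\lessdot y$ the length $\tau_d$, where $d=-(\alpha_x,\alpha_y)$. For $x<y$, let $\delta=\delta(x,y)$ be the product of the lengths along a saturated chain. Lemma 3.1 shows that the choice of chain does not matter. Define
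$$W(\sigma)=\frac{\prod_{\text{adjacent colours}}f_{t_d}(\sigma_{xy};\delta/\tau_d)}{\prod_{\text{equal colours}}f_{T}(\sigma_{xy};\delta)\,f_T(\sigma_{xy};\delta/T)},$$
with $d=-(\alpha_x,\alpha_y)$ in the numerator and $T=t_{d_x}$ in the denominator.

**Theorem 1.3.** *For every heap $P$ as above we have*
$$\sum_\sigma W(\sigma)\,z^\sigma=\prod_{x\in P}\Pi(z^{\beta_x};t_{d_x}).\tag{1.3}$$

Theorem 1.2 is the simply laced case, where all $d_i=1$ and $\delta=t^{\rho/2}$.

Now let $\Lambda$ and the admissible word be arbitrary. Let $L(\Lambda)$ be the integrable highest weight module of the quantized enveloping algebra, with generators $E_i,F_i$ and parameter $\omega$. Its weight space of weight $\mu$ is spanned by
$$v_\mu=F_{i_\ell}^{(m_\ell)}\cdots F_{i_1}^{(m_1)}v_\Lambda,$$
where the exponents denote divided powers. For each sequence $\mathbf j=(j_1,\dots,j_N)$ with $\sum_a\alpha_{j_a}=\Lambda-\mu$, define $\chi_{\mathbf j}\in\mathbb Z[\omega^{\pm1}]$ by
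$$F_{j_N}\cdots F_{j_1}v_\Lambda=\chi_{\mathbf j}(\omega)\,v_\mu.$$
For a linear form $\lambda$ on the root lattice, set
$$J_{\mathbf j}(\lambda)=\int_{1>X_1>\dots>X_N>0}\prod_aX_a^{\lambda(\alpha_{j_a})+gd_{j_a}-1}(1-X_a)^{-g(\Lambda,\alpha_{j_a})}\prod_{a<b}(X_a-X_b)^{g(\alpha_{j_a},\alpha_{j_b})}\,dX.$$
We write $\mathrm B$ for Euler's beta function.

**Theorem 1.4.** *Let $g>0$ be sufficiently small and let $\operatorname{Re}\lambda(\alpha_i)>1/2$ for all $i$. Then*
$$\sum_{\mathbf j}\chi_{\mathbf j}(e^{\pi\sqrt{-1}\,g})\,J_{\mathbf j}(\lambda)=\prod_{k=1}^\ell\prod_{e=1}^{m_k}\mathrm B\bigl(\lambda(\beta_k)+e\,gd_{i_k},\,1-gd_{i_k}\bigr).\tag{1.4}$$

The integrand is the master function of the Knizhnik–Zamolodchikov equations for two points. Mukhin and Varchenko [MV00] conjectured that its integral over a suitable domain is a product of gamma functions whenever the associated space of singular vectors is one-dimensional. Earlier evaluations include Selberg's, those for symmetric powers in types $A_2$ [TV03] and $A_n$ [Wa09], and those for the vector representations of types $B,C,D$ [MT05]. For integrals containing a weight function, the difference equations of [TV00] control the dependence on $\lambda$ up to periodic factors.

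Theorem 1.4 supplies both the domain and the value for all extremal weights in all types. It does not cover one-dimensional weight spaces that are not extremal, so it does not prove the whole conjecture of [MV00].

**Corollary 1.5** [minuscule word in Theorem 1.4]. *Let $\mathcal O(P)$ be the set of order-preserving maps $X:\hat P\to(0,1]$ with $X_{\hat1}=1$. Then*
$$\int_{\mathcal O(P)}\prod_{x\in P}X_x^{\lambda(\alpha_x)+gd_x-1}\prod_{x<y\in\hat P}(X_y-X_x)^{g(\alpha_x,\alpha_y)}\,dX=\prod_{x\in P}\mathrm B\bigl(\lambda(\beta_x)+gd_x,\,1-gd_x\bigr).$$

The minuscule posets of types $E_6$ and $E_7$ give integrals of dimensions $16$ and $27$.

Two small cases illustrate the theorems. In type $B_2$, with $d_1=1$ and $d_2=2$, the word $(1,2,1)$ has hook roots $\alpha_1+\alpha_2$, $2\alpha_1+\alpha_2$, $\alpha_1$. The coefficient of $z_1^2z_2$ in (1.3) comes from $\sigma=(1,1,1)$ and $\sigma=(0,1,2)$, and reads
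$$\frac{(1-t)(1-t^3/q)}{(1-q)(1-t^2)}+\frac{(1-t^2/q)(1-t)(1-qt)}{(1-q)^2(1-t^2)}=\frac{1-t^2/q}{1-q}+\frac{(1-t)^2}{(1-q)^2}.$$
In type $A_2$, take $\Lambda$ to be the highest root and the word $(1,2)$. With $\lambda_i=\lambda(\alpha_i)$, formula (1.4) becomes
$$2\cos(\pi g)\,J_{122}+J_{212}=\mathrm B(\lambda_1+\lambda_2+g,1-g)\,\mathrm B(\lambda_2+g,1-g)\,\mathrm B(\lambda_2+2g,1-g).$$

## 2. The exchange identity

We first recall three formulas from [Ma95, VI.6, Ex. 2; VI.7, Ex. 6]. The coefficients $\psi_{\kappa/\nu}$ and $\varphi_{\kappa/\nu}$ of the one-variable skew Macdonald polynomials vanish unless $\kappa/\nu$ is a horizontal strip. For such a strip, with $f_{ij}(r)=f(r;t^{j-i})$, we have
$$\psi_{\kappa/\nu}=\prod_{1\le i\le j<n}\frac{f_{ij}(\kappa_i-\nu_j)f_{ij}(\nu_i-\kappa_{j+1})}{f_{ij}(\nu_i-\nu_j)f_{ij}(\kappa_i-\kappa_{j+1})}\tag{2.1}$$
if $\nu$ has fewer than $n$ parts, and
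$$\varphi_{\kappa/\nu}=\prod_{1\le i\le j\le n}\frac{f_{ij}(\kappa_i-\nu_j)}{f_{ij}(\kappa_i-\kappa_j)}\prod_{1\le i\le j<n}\frac{f_{ij}(\nu_i-\kappa_{j+1})}{f_{ij}(\nu_i-\nu_{j+1})}\tag{2.2}$$
if $\kappa$ has at most $n$ parts. For partitions $a$ and $b$, the skew Cauchy identity is
$$\sum_\kappa\psi_{\kappa/a}\,\varphi_{\kappa/b}\,z^{|\kappa|-|a|}=\Pi(z;t)\sum_\nu\psi_{b/\nu}\,\varphi_{a/\nu}\,z^{|b|-|\nu|}.\tag{2.3}$$

**Lemma 2.1.** *Identity (1.1) holds when $p_j=t^{-j}$ and $b_1\ge a_2\ge b_2\ge\dots\ge a_n\ge b_n\ge0$.*

*Proof.* Take $a=(a_2,\dots,a_n)$ and $b=(b_1,\dots,b_n)$ in (2.3). The partitions that contribute are $\kappa=(k_1,\dots,k_n)$ and $\nu=(k_2,\dots,k_n)$, with $k$ in the range of (1.1). Put
$$D=\prod_{1\le i\le j<n}f_{ij}(a_{i+1}-a_{j+1})\,f_{ij}(b_i-b_{j+1}).$$
Apply (2.1) and (2.2), using $n-1$ in place of $n$ for $\varphi_{a/\nu}$. This gives $\psi_{\kappa/a}\varphi_{\kappa/b}=R(k)/D$ and $\psi_{b/\nu}\varphi_{a/\nu}=R^-(k)/D$. Multiplying (2.3) by $Dz^{|a|}$ yields (1.1). ∎

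*Proof of Theorem 1.1.* Fix the integers $a_j,b_j$. Add an integer $M_j$ to each of $a_j,b_j,k_j$, and use
$$f(r+M;u)=f(M;u)\,f(r;uq^M).$$
Up to a constant factor, this changes $R$ and $R^-$ in the same way as replacing $p_j$ by $p_jq^{M_j}$.

The constant is the same for $R$ and $R^-$. Indeed, with $M=M_i-M_j$, the pair $i<j$ contributes $f(M;u_{ij})f(M;u_{ij}/t)$ to both if $i\ge2$, and $f(M;u_{1j}/t)$ to both if $i=1$. The powers of $z$ on both sides of (1.1) are multiplied by $z^{M_1+\dots+M_n}$.

When $M_n$ and all the differences $M_j-M_{j+1}$ are large, the shifted data satisfy the inequalities of Lemma 2.1. The constant is nonzero at $p_j=t^{-j}$. Hence (1.1) holds for the original data at the points
$$p_j/p_{j+1}=tq^{N_j}\qquad(1\le j<n),$$
for all sufficiently large integers $N_j$.

On each side of (1.1), the coefficient of a given power of $z$ is a rational function of the ratios $p_j/p_{j+1}$. Two rational functions that agree on a product of infinite sets are equal. ∎

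## 3. Heaps and the hook formula

This section proves Theorem 1.3, and with it Theorem 1.2. We remove the last letter of the word and sum over all elements of its colour at once. For $q=t$, this is the local move familiar from Pak's proof of the hook formula [Pa01].

Let $i=i_\ell$, and let $x_1<\dots<x_n$ be the elements of colour $i$. Thus $x_1$ is the last letter. A *neighbour* is an element $y\in\hat P$ whose colour is adjacent to $i$. Its *multiplicity* is $|C_{i,i_y}|$. All neighbours lie above $x_1$.

**Lemma 3.1.** *There is exactly one neighbour $x_n^+$ above $x_n$. It has multiplicity one and covers $x_n$. The neighbours between $x_j$ and $x_{j+1}$ form one of three configurations:*

*(a) two incomparable elements of multiplicity one, each covering $x_j$ and covered by $x_{j+1}$;*

*(b) two elements of multiplicity one, with $x_j\lessdot x_j^+<x_{j+1}^-\lessdot x_{j+1}$;*

*(c) one element $y$ of multiplicity two, with $x_j\lessdot y\lessdot x_{j+1}$.*

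*Moreover, there is a function $p$ on $\hat P$ such that $p(x)/p(y)$ is the length of each covering pair $x\lessdot y$.*

*Proof.* At an occurrence $k$ of the letter $i$, the condition $m_k=1$ says the following. The earlier neighbours have total multiplicity equal to one plus twice the number of earlier occurrences of $i$. So the total multiplicity is one above $x_n$, and two between $x_j$ and $x_{j+1}$.

The same holds for every colour. Therefore the two elements of a covering pair always have adjacent colours. In particular, a saturated chain that starts or ends at some $x_j$ does so through a neighbour. This gives the assertion on $x_n^+$ and the three configurations.

We construct $p$ by induction on $\ell$. The new element $x_1$ is covered by a single element, except in case (a). In that case it is covered by two elements, both covered by $x_2$, and all four lengths equal $\tau_{d_i}$. So $p(x_1)$ is well defined. ∎

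*Proof of Theorem 1.3.* We use induction on $\ell$, the empty word being trivial. Let $P'=P\setminus\{x_1\}$, $T=t_{d_i}$, $\tau=T^{1/2}$ and $p_j=p(x_j)$.

Fix an order-reversing map $\sigma$ on the elements whose colour is not $i$, with $\sigma(\hat1)=0$. In case (a), name the two neighbours $x_j^+,x_{j+1}^-$ so that $\sigma(x_j^+)\ge\sigma(x_{j+1}^-)$. In cases (a) and (b) we have
$$p(x_j^+)=p_j/\tau,\qquad p(x_{j+1}^-)=p_{j+1}\tau.\tag{3.1}$$
The first equality also holds for $j=n$.

In case (c), put $\xi=\tau q^{-1/2}$, so that $\tau_{2d_i}=\tau\xi$. Replace $y$ by two copies $x_j^+,x_{j+1}^-$ that carry the value $\sigma(y)$ and have positions $p(y)\xi$ and $p(y)/\xi$. Then (3.1) holds again. Since $\tau/\xi=q\xi/\tau$, we have
$$f_{t_{2d_i}}(r;\delta/\tau\xi)=f_T(r;\delta\xi/\tau)\,f_T(r;\delta/\xi\tau).$$
So in its factors with the elements of colour $i$, the element $y$ contributes exactly as its two copies would with multiplicity one.

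Put $b_j=\sigma(x_j^+)$, $a_j=\sigma(x_j^-)$ and $k_j=\sigma(x_j)$. The extensions of $\sigma$ to $P$ correspond to the range of summation on the left of (1.1). The extensions to $P'$ correspond to the range on the right.

By (3.1), the factors of $W$ that involve the colour $i$ multiply to $R(k)$ for $P$ and to $R^-(k)$ for $P'$, with $T$ in place of $t$. The other factors are the same for $P$ and $P'$, and do not depend on $k$.

No denominator vanishes in this specialization. Indeed, the arguments $r$ of the factors $f_T(r;\cdot)$ are nonnegative. Also $u_{j,j+1}/T$ is a monomial with nonnegative exponents in $q^{1/2}$ and $(t/q)^{1/2}$.

Now apply Theorem 1.1 with $z=z_i$. We have
$$\sum a_j+\sum b_j=\sum_y|C_{i,i_y}|\,\sigma(y),$$
where $y$ runs over the neighbours. Hence the monomial on the right of (1.1) effects the substitution $z^\gamma\mapsto z^{s_i\gamma}$. Summing over the fixed values of $\sigma$, we obtain for the left-hand sides $Z_P,Z_{P'}$ of (1.3)
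$$Z_P=\Pi(z_i;T)\cdot s_i(Z_{P'}).$$
The hook roots of $P$ are $\alpha_i$ and the images under $s_i$ of the hook roots of $P'$. This completes the induction. ∎

## 4. A reflection formula for Selberg type integrals

In this section we let $q$ tend to $1$ in the exchange identity, choosing the interpolated parameters $p_j$ on the unit circle. Passing from Macdonald sums to Selberg integrals follows [Wa09], and describing domains of integration by a quantum group follows [FW91]. Related reflection formulas are used in conformal field theory [FLNO09].

Let $0<g<1$, and assume that $\omega=e^{\pi\sqrt{-1}\,g}$ is transcendental. Put $[k]=(\omega^k-\omega^{-k})/(\omega-\omega^{-1})$. Let $U=U_\omega(\mathfrak{sl}_2)$, with
$$\Delta E=E\otimes1+K\otimes E,\qquad \Delta F=F\otimes K^{-1}+1\otimes F.$$
Let $V_m$ be the irreducible module of highest weight $m$, with highest vector $h_m$. Write $V=V_1$, $v_+=h_1$ and $v_-=Fv_+$.

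To each word $\mathbf u$ in two letters $x,y$ we attach a vector by the rules
$$|\emptyset\rangle=1,\qquad|\mathbf uy\rangle=|\mathbf u\rangle\otimes v_+,\qquad|\mathbf ux\rangle=F|\mathbf u\rangle.$$
Fix $y_1\ge\dots\ge y_r>0$. If $\mathbf u$ contains $r$ letters $y$, set
$$I_{\mathbf u}(c)=\int\prod_ax_a^{c-1}\prod_{a<b}(x_a-x_b)^{2g}\prod_{a,e}|x_a-y_e|^{-g}\,dx.$$
The integral is over those $x_1>x_2>\dots>0$ for which all the points, read in decreasing order, spell $\mathbf u$.

Let $m\ge1$, and let $\eta:V^{\otimes r}\to V_m$ be a module map. For words with $(r+m)/2$ letters $x$, define $\zeta$ by $\eta|\mathbf u\rangle=\zeta(\mathbf u)F^{(m)}h_m$. For words with $(r-m)/2$ letters $x$, define $\zeta'$ by $\eta|\mathbf u\rangle=\zeta'(\mathbf u)h_m$.

Both coefficients vanish on words that begin with $x$, and $\zeta'$ also vanishes on words that end with $x$. Terms with zero coefficient are omitted from the sums below.

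**Proposition 4.1.** *Let $c>0$. If the $y_e$ are distinct, or if $rg<1$, then*
$$\sum_{\mathbf u}\zeta(\mathbf u)I_{\mathbf u}(c)=\prod_{e=0}^{m-1}\mathrm B(c+eg,1-g)\;(y_1\cdots y_r)^{c-g}\sum_{\mathbf u}\zeta'(\mathbf u)I_{\mathbf u}(2g-c).\tag{4.1}$$

We need the following limit of Theorem 1.1. Take intervals $(y_j^-,y_j^+)$ for $1\le j\le n$, with $y_1^-=0$ and all other endpoints positive. The intervals may overlap. Take angles $1>\theta_1>\dots>\theta_n>0$, and put $\epsilon_{ij}=e^{\sqrt{-1}(\theta_i-\theta_j)}$. With principal branches, define
$$\Psi=\prod_j\Bigl(1-\frac{x_j}{y_j^+}\Bigr)^{-g}\Bigl(1-\frac{y_j^-}{x_j}\Bigr)^{-g}\prod_{i<j}\Bigl[\Bigl(1-\epsilon_{ij}\frac{x_i}{x_j}\Bigr)^{2g}\prod_\pm\Bigl(1-\epsilon_{ij}\frac{x_i}{y_j^\pm}\Bigr)^{-g}\Bigl(1-\epsilon_{ij}\frac{y_i^\pm}{x_j}\Bigr)^{-g}\Bigr].$$
Let $\Psi^-$ be the product of the factors that do not contain $x_1$. Let $Y$ be the product of the $2n-1$ positive endpoints.

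**Lemma 4.2.** *With $x_j$ running over $(y_j^-,y_j^+)$, we have*
$$\int\Psi\prod_{j\ge1}x_j^{c-1}dx_j=\mathrm B(c,1-g)\,Y^c\int\Psi^-\prod_{j\ge2}x_j^{-c-1}dx_j.\tag{4.2}$$

*Proof.* In (1.1), put $t=q^{1-g}$, $z=q^c$, $p_j=e^{\sqrt{-1}\theta_j}$ and $x_j=q^{k_j}$. Let $q\to1^-$ in such a way that $q^{b_j}\to y_j^+$ and $q^{a_j}\to y_j^-$.

We have $f(k;u)=\phi(u)/\phi(q^ku)$, where $\phi(w)=(tw)_\infty/(qw)_\infty$. The logarithm of $\phi(w)$ is a Riemann sum for $g\log(1-w)$. Hence $\phi(w)\to(1-w)^g$ locally uniformly off $[1,\infty)$.

In the factors with $i<j$, the arguments $q^ku$ stay in a compact subset of this domain. These factors therefore converge uniformly. The constants $\phi(u_{ij})$ and $\phi(u_{ij}/t)$ occur to the same net powers on both sides, and cancel.

For the remaining factors we use
$$f(k;1)=\frac{\Gamma_q(k+1-g)}{\Gamma_q(1-g)\Gamma_q(k+1)},\qquad(1-q)^{1-g}\,\Pi(q^c;t)=\frac{\Gamma_q(c)}{\Gamma_q(c+1-g)}.$$
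When $q^k\to w\in(0,1)$, the quantity $(1-q)^{-g}f(k;1)$ tends to $(1-w)^{-g}/\Gamma(1-g)$. By the log-convexity of $\Gamma_q$, it is bounded by a constant times $(1-q^{k+1})^{-g}$.

Multiply (1.1) by $(1-q)^{n-(2n-1)g}\,\Gamma(1-g)^{2n-1}$. Dominated convergence gives (4.2). ∎

*Proof of Proposition 4.1.* In the first two steps the $y_e$ are distinct.

*Step 1: the case $m=1$.* Let $\mathrm{ev}:V\otimes V\to\mathbb C$ be the module map with $\mathrm{ev}(v_-\otimes v_+)=1$. The space $\operatorname{Hom}_U(V^{\otimes r},V)$ is spanned by successive contractions of adjacent factors by $\mathrm{ev}$ [FK97]. We may assume that $\eta$ is such a map.

Then $\eta$ joins the points in non-crossing pairs $y_j^-<y_j^+$ for $2\le j\le n$. It leaves one point $y_1^+$, which lies inside no pair. Number the pairs so that each comes after every pair that surrounds it. The pair $n$ then consists of two consecutive points.

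Induction on $k$ gives
$$F^k(v\otimes v_+)=\omega^{-k}F^kv\otimes v_++[k]\,F^{k-1}v\otimes v_-.$$
Consequently, contracting the pair $n$ gives the recursion
$$\zeta(\mathbf u_1\,yx^ky\,\mathbf u_2)=[k]\,\bar\zeta(\mathbf u_1\,x^{k-1}\,\mathbf u_2),\tag{4.3}$$
where $\bar\zeta$ belongs to the remaining pairs. The same recursion holds for $\zeta'$. The initial values are $\zeta(yx)=1$, $\zeta(xy)=0$ and $\zeta'(y)=1$.

Now let all the angles tend to zero in (4.2). Since $|1-\epsilon_{ij}w|\ge|1-w|$ for $w>0$, dominated convergence applies. A factor $(1-\epsilon_{ij}w)^{eg}$ tends to $|1-w|^{eg}$ if $w<1$, and to $\omega^{-e}|1-w|^{eg}$ if $w>1$.

Consider first the moduli. The left integrand becomes the integrand of $I(c)$, multiplied by
$$\prod_{j\ge1}(y_j^+)^{jg}\prod_{j\ge2}(y_j^-)^{(j-1)g}.$$
The right integrand becomes the integrand of $I(2g-c)$, multiplied by the same monomial and by $Y^{-g}$.

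Consider next the phases. For $i<j$, the points $y_i^\pm$ lie outside the interval $j$. So the factors in $y_i^\pm/x_j$ have constant phases, which are the same on both sides and cancel.

The three factors that join $x_i$ to $y_n^+,x_n,y_n^-$ have total phase $1$ if $x_i$ lies outside the interval $n$. The total phase is $\omega^{-1}$ if $x_n<x_i<y_n^+$, and $\omega$ if $y_n^-<x_i<x_n$. If the interval contains $k$ variables, summing over which of them is $x_n$ gives
$$\omega^{k-1}+\omega^{k-3}+\dots+\omega^{1-k}=[k].$$
Thus the total coefficients of the ordered regions satisfy (4.3), with the same initial values. They are therefore $\zeta$ and $\zeta'$, and (4.1) follows for $m=1$.

*Step 2: from $m$ to $m+1$.* Let $\eta:V^{\otimes r}\to V_{m+1}$ be given. Let $\varpi:V_{m+1}\otimes V\to V_m$ be the module map with $\varpi(Fh_{m+1}\otimes v_+)=h_m$. The map $v\mapsto\varpi(v\otimes v_+)$ commutes with $E$, so
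$$\varpi(F^{(k)}h_{m+1}\otimes v_+)=F^{(k-1)}h_m\qquad(1\le k\le m+1).$$
The coefficients of $\tilde\eta=\varpi\circ(\eta\otimes1)$ therefore satisfy $\tilde\zeta(\mathbf uy)=\zeta(\mathbf u)$. For $\mathbf u$ ending in $y$, they also satisfy
$$\tilde\zeta'(\mathbf uxy)=\zeta'(\mathbf u),\qquad\tilde\zeta'(\mathbf ux^ky)=0\quad(k\ge2).$$

Apply (4.1) to $\tilde\eta$, with $c+g$ in place of $c$ and with an extra smallest point $\varepsilon$. Let $\varepsilon\to0$.

On the left, the part where some variable is below $2\varepsilon$ is $O(\varepsilon^c)$. The rest tends to $\sum\zeta(\mathbf u)I_{\mathbf u}(c)$.

On the right there is a prefactor $\varepsilon^c$. It kills the terms with no variable in $(\varepsilon,y_r)$. In the other terms exactly one variable $x$ lies in this interval. The measure
$$\varepsilon^c\,x^{g-c-1}(x-\varepsilon)^{-g}\,dx$$
concentrates at $0$, with limiting mass $\mathrm B(c,1-g)$. In the limit, each remaining variable has exponent $(g-c-1)-g+2g=2g-c-1$, and each $y_e$ has exponent $c-g$. This is (4.1) for $m+1$.

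*Step 3: coinciding points.* If $rg<1$, Hölder's inequality bounds $\prod_e|x-y_e|^{-g}$ locally in $L^p$ for some $p>1$, uniformly in the $y_e$. The integrands are therefore uniformly integrable as the points merge, and (4.1) passes to the limit. ∎

## 5. Selberg integrals for extremal weights

To prove Theorem 1.4 we apply Proposition 4.1 to the variables of one colour. The next lemma shows that the other variables can be treated as clusters of points $y$.

**Lemma 5.1.** *Let $M$ be a finite-dimensional $U$-module and $L$ an integrable one. Let $G:M\to L$ be a linear map that commutes with $E$ and raises weights by $k\ge0$. Then there is a module map $M\otimes V^{\otimes k}\to L$ that sends $v\otimes v_+^{\otimes k}$ to $Gv$.*

*Proof.* Let $Z_k$ be the Verma module, with highest vector $h$. The module $M\otimes Z_k$ is induced from $M\otimes h$, on which $E$ acts as $E\otimes1$. So $G$ extends to a module map on $M\otimes Z_k$. Its image $L_0$ is finite-dimensional, because $L$ is integrable.

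By duality this map corresponds to a map $Z_k\to M^*\otimes L_0$, which factors through $V_k$. Finally, $V_k$ is a quotient of $V^{\otimes k}$. ∎

*Proof of Theorem 1.4.* We begin with convergence. Put $X_0=1$, $w_a=X_a/X_{a-1}$ and $\gamma_a=\alpha_{j_a}+\dots+\alpha_{j_N}$. In these variables the integrand of $J_{\mathbf j}$ has the form
$$\prod_aw_a^{\lambda(\gamma_a)+O(g)-1}\prod_{a\le b}(1-w_a\cdots w_b)^{O(g)}.$$
Hence, for small $g$, the integral converges absolutely and is holomorphic on the convex domain
$$\mathcal D_{\mathbf j}=\{\lambda:\operatorname{Re}\lambda(\gamma_a)>1/2\text{ for all }a\}.$$
By continuity in $g$, we may assume that $\omega=e^{\pi\sqrt{-1}\,g}$ is transcendental.

Let $S_\mu(\lambda)$ be the left-hand side of (1.4). We use induction on $\ell$, the empty word being trivial. Put $i=i_\ell$, $m=m_\ell$ and $\mu'=s_i\mu$.

Since $\mu'+\alpha_i$ is not a weight of $L(\Lambda)$, only sequences that do not end in $i$ occur in $S_{\mu'}$. The formula for $S_{\mu'}$ extends analytically to the intersection of their domains $\mathcal D_{\mathbf j}$. Take $\lambda$ real, with the values $\lambda(\alpha_j)$, $j\ne i$, large compared with $\lambda(\alpha_i)$. Then $\lambda\circ s_i$ lies in this intersection. It suffices to prove (1.4) on this open set of real $\lambda$.

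Fix the subsequence of $\mathbf j$ formed by the letters different from $i$, and fix the corresponding variables. Form a list $y_1\ge\dots\ge y_r$ by repeating the point $1$ exactly $\langle\Lambda,\alpha_i^\vee\rangle$ times, and each variable of colour $j$ exactly $|C_{ij}|$ times. To the sequence $\mathbf j$ attach the word $\mathbf u$ obtained as follows: begin with $y^{\langle\Lambda,\alpha_i^\vee\rangle}$, then replace each $i$ by $x$ and each $j\ne i$ by $y^{|C_{ij}|}$.

Let $U$ act on $L(\Lambda)$ through $E_i,F_i,K_i$, so that its parameter is $\omega^{d_i}$. For $j\ne i$, the operator $F_j$ commutes with $E_i$ and raises $U$-weights by $|C_{ij}|$. Starting from the map $1\mapsto v_\Lambda$, repeated use of Lemma 5.1 gives a module map
$$\Theta:V^{\otimes r}\to L(\Lambda),\qquad\Theta|\mathbf u\rangle=F_{j_N}\cdots F_{j_1}v_\Lambda.$$
This holds for every sequence with the fixed subsequence, whatever its number of letters $i$.

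The vector $v_{\mu'}$ generates a direct summand isomorphic to $V_m$, and $v_\mu=F_i^{(m)}v_{\mu'}$. Let $\eta$ be $\Theta$ followed by a projection onto this summand. Then $\zeta(\mathbf u)$ and $\zeta'(\mathbf u)$ are the coefficients $\chi_{\mathbf j}$ for $\mu$ and for $\mu'$ respectively.

The integral over the variables of colour $i$ is thus the left-hand side of (4.1), with $gd_i$ in place of $g$ and $c=\lambda(\alpha_i)+gd_i$. We may assume that $rgd_i<1$.

On the right-hand side of (4.1), the exponent $c$ becomes $-\lambda(\alpha_i)+gd_i$. The factor $(y_1\cdots y_r)^{\lambda(\alpha_i)}$ adds $|C_{ij}|\lambda(\alpha_i)$ to the exponent of each variable of colour $j$. Together these changes replace $\lambda$ by $\lambda\circ s_i$. Integrating over the remaining variables and summing over the subsequences, we get
$$S_\mu(\lambda)=\prod_{e=1}^m\mathrm B\bigl(\lambda(\alpha_i)+e\,gd_i,\,1-gd_i\bigr)\;S_{\mu'}(\lambda\circ s_i).$$
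By the definition of the hook roots, this completes the induction. ∎

## 6. Specializations

*Proof of Corollary 1.5.* Suppose that $\chi_{\mathbf j}\ne0$, and let $j$ be the last letter of $\mathbf j$. Then $\mu+\alpha_j$ is a weight. Since $\mu$ is extremal, this forces $\langle\mu,\alpha_j^\vee\rangle<0$.

In a minuscule word, this pairing equals $-1$ plus the total multiplicity of the letters adjacent to $j$ that follow the last occurrence of $j$. So $j$ is the colour of a minimal element of $P$. Deleting this element leaves a minuscule word, and $v_\mu=F_jv_{\mu+\alpha_j}$.

By induction, $\chi_{\mathbf j}=1$ if $\mathbf j$ lists the colours along a linear extension of $P$ from the top, and $\chi_{\mathbf j}=0$ otherwise. The corresponding simplices tile $\mathcal O(P)$ up to a set of measure zero. ∎

At $t=q$ every weight in (1.3) equals $1$, and we recover the Peterson–Proctor formula. The value $t=0$ gives the following identity.

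**Corollary 6.1** [$t=0$ in Theorem 1.2]. *Call a pair $x<y$ a diamond if its elements have the same colour and $\rho(x,y)=2$. Then*
$$\sum_\sigma\frac{\prod_{\text{diamonds}}(q)_{\sigma_{xy}}}{\prod_{x\lessdot y\text{ in }\hat P}(q)_{\sigma_{xy}}}\,z^\sigma=\prod_{x\in P}\frac1{(z^{\beta_x})_\infty}.$$

**Corollary 6.2** [$g\to0$ in Theorem 1.4]. *We have*
$$\sum_{\mathbf j}\chi_{\mathbf j}(1)\prod_{a=1}^N\frac1{\lambda(\alpha_{j_a}+\dots+\alpha_{j_N})}=\prod_{k=1}^\ell\frac1{\lambda(\beta_k)^{m_k}}.$$

For minuscule words the last identity is a known form of Nakada's coloured hook formula [Na08]. Identities of this kind for flag minors appear in [Ca21].
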